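\documentclass{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Affine pavings in all types]{Affine pavings for Springer fibers and Hessenberg varieties in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex reductive group. An element $x$ of $Lie(G)$, a parabolic subgroup $P$, and a $P$-stable subspace of $Lie(G)$ determine a closed subvariety of $G/P$. Springer fibers, Spaltenstein varieties, and Hessenberg varieties all arise in this way. L.~Fresse proved that such a variety has an affine paving when $G$ is classical, $x$ is nilpotent, and the subspace lies in $Lie(P)$. We remove all three hypotheses. In particular, the Springer fibers of type $E_8$ have affine pavings.
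\end{abstract}

\maketitle

\section{Introduction}

\subsection{The variety $\cP_{x,\ii}$}
Let $G$ be a connected reductive group over $\C$, with Lie algebra $\g$ and adjoint action $(g,x)\mapsto g\cdot x$. Let $P\subset G$ be a parabolic subgroup, with Lie algebra $\mathfrak p$.

\begin{definition}
For $x\in\g$ and a $P$-stable subspace $\ii\subset\g$, put
\[\cP_{x,\ii}=\{gP\in G/P: g^{-1}\cdot x\in\ii\}.\]
\end{definition}

\begin{example}\label{ex}
(a) Let $x$ be nilpotent. Taking for $\ii$ the algebra $\mathfrak p$ or its nilradical gives the Steinberg and Spaltenstein varieties. If $P$ is a Borel subgroup, both are the Springer fiber of $x$.

(b) If $P$ is a Borel subgroup and $\ii\supset\mathfrak p$, we get the Hessenberg varieties.

(c) Let $\g=\bigoplus\g_j$ be the Dynkin grading of a nilpotent element $e$, and let $\mathfrak p=\g_{\geq0}$. The varieties $\cP_{x,\g_{\geq2}}$ are the fibers of the resolution $G\times_P\g_{\geq2}\to\overline{G\cdot e}$.
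\end{example}

\subsection{Affine pavings}
A partition $X=X_1\sqcup\dots\sqcup X_k$ is an \emph{$\alpha$-partition} if all the unions $X_1\cup\dots\cup X_l$ are closed. It is an \emph{affine paving} if in addition each $X_l$ is an affine space.

Springer fibers have affine pavings in type $A$ by Spaltenstein \cite{Sp}. The same holds in the other classical types by De Concini, Lusztig, and Procesi \cite{DLP}, and in types $G_2$, $F_4$, $E_6$ (see \cite{DLP,SpE6}). Type $E_7$ was settled by De Concini and Maffei \cite{DM}. In type $E_8$ the homological and motivic consequences of a paving are known \cite{DLP,Eb}, but to our knowledge the existence of a paving has remained open.

The starting point of this paper is the theorem of Fresse \cite[Theorem 1]{Fr}: \emph{$\cP_{x,\ii}$ has an affine paving if $x$ is nilpotent, $\ii\subset\mathfrak p$, and $x$ is regular in each exceptional factor of a minimal Levi subalgebra containing it.} Xue \cite{Xue} treated types $G_2$, $F_4$, $E_6$ when $P$ is a Borel subgroup and $\ii$ lies in its nilradical. Hessenberg varieties were paved by Tymoczko \cite{Ty} in type $A$, and by Precup \cite{Pr} when the nilpotent part of $x$ is regular in a Levi subalgebra. Precup and Sommers \cite{PS} showed that nilpotent Hessenberg varieties of any type have no odd cohomology.

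\subsection{Statement of main result}

\begin{theorem}\label{main}
For every connected reductive group $G$, every parabolic subgroup $P$, every $P$-stable subspace $\ii\subset\g$, and every $x\in\g$, the variety $\cP_{x,\ii}$ has an affine paving.
\end{theorem}

\begin{corollary}
In every type, including $E_8$, all Springer fibers, Steinberg varieties, Spaltenstein varieties, and Hessenberg varieties have affine pavings. So do all fibers of the resolutions in Example \ref{ex}\,{\rm(c)}.
\end{corollary}

The last assertion concerns a question of Juteau, Mautner, and Williamson \cite{JMW}, which was answered for classical groups in \cite{Fr}.

\subsection{Organization of the paper}
Section \ref{s2} collects elementary ways of producing pavings. Section \ref{s3} reduces the theorem to seven distinguished nilpotent orbits of exceptional type. This reduction follows \cite{DLP}, as extended in \cite{Fr,Pr,PS,Xue}, and it uses Fresse's theorem for the classical groups.

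The new work is in Sections \ref{s4}--\ref{s6}. The hardest orbit is $E_8(a_7)$. It corresponds to a generic quadruple of alternating forms in five variables, an object well known to determine five points of $\PP^3$ (see \cite{WY}). Projecting from one of these points leads to configurations attached to a pencil of conics, which we pave in Section \ref{s4}. In Section \ref{s5} we stratify the varieties for $E_8(a_7)$ by affine bundles over such configurations. A few strata are not paved by themselves, and the main step is to merge them with adjacent strata. Section \ref{s6} treats the other orbits. No computer calculation is used.

\section{Preliminaries on affine pavings}\label{s2}

All varieties are reduced. We call a variety \emph{paved} if it is empty or has an affine paving. An \emph{affine bundle} is a torsor under a vector bundle. The following standard facts will often be used without mention.

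\begin{itemize}
\item[(P1)] A variety with an $\alpha$-partition into paved pieces is paved. Preimages of $\alpha$-partitions are $\alpha$-partitions. Products of paved varieties are paved, and so are unions of connected components of a paved variety.
\item[(P2)] Vector bundles on $\A^n$ are trivial (Quillen--Suslin). Hence affine bundles and flag bundles over a paved variety are paved.
\item[(P3)] Let $\C^*$ act on a smooth projective variety, and let $\rho(x)=\lim_{t\to0}t\cdot x$. The sets $\rho^{-1}(Z)$, for $Z$ a component of the fixed locus, form an $\alpha$-partition. If $Z'\subset Z$ is locally closed and paved, then $\rho^{-1}(Z')$ is paved (\cite{BB}, \cite[\S1]{DLP}).
\item[(P4)] The blow-up of a smooth paved surface at a point is paved. A subvariety of $\PP^1\times\PP^1$ given by equations of bidegree at most $(1,1)$ is paved.
\end{itemize}

\begin{lemma}\label{plane}
Let $X'\to\PP^2$ be a morphism, $\Delta\subset\PP^2$ a line, and $\kappa\in\Delta$. If the preimages of $\kappa$, $\Delta$, and $\PP^2\setminus\Delta$ are paved, then so is $X'\times_{\PP^2}\mathrm{Bl}_\kappa\PP^2$.
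\end{lemma}

\begin{proof}
Partition $\mathrm{Bl}_\kappa\PP^2$ into the strict transform of $\Delta$, the rest of the exceptional curve, and $\PP^2\setminus\Delta$.
\end{proof}

Throughout, the index of a member of a flag is its dimension.

\begin{lemma}\label{constant}
Let $\mathcal G_1\subset\dots\subset\mathcal G_r=\mathcal F$ be a chain of subbundles of a vector bundle over a paved variety. Let $\lambda$ be a linear form on $\mathcal F$ whose restriction to each $\mathcal G_i$ is either zero or nowhere zero. Then any variety of partial flags $F_\bullet$ in the fibers of $\mathcal F$, defined by inclusions $\mathcal G_i\subset F_{j(i)}$ and a condition $\lambda(F_k)=0$, is paved.
\end{lemma}

\begin{proof}
Over each cell, $\mathcal F$ has a basis adapted to the chain in which $\lambda$ is zero or a coordinate. The inclusions define a union of Schubert cells. In echelon coordinates, the condition $\lambda(F_k)=0$ cuts out of each Schubert cell a coordinate subspace or the empty set.
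\end{proof}

Let $\Gamma$ be a group acting linearly on a space $V$, and fix $e\in V$. For a closed subgroup $H\subset\Gamma$ and an $H$-stable subspace $U\subset V$, put
\[X(H,U)=\{gH\in\Gamma/H:g^{-1}\cdot e\in U\}.\]
We call $e$ \emph{generic} if its orbit is dense. In that case the orbit map $\Gamma\to V$ is smooth. So $X(H,U)$ is empty or smooth of pure codimension $\dim V/U$ in $\Gamma/H$ (cf.\ \cite[\S2]{DLP}).

\begin{lemma}\label{group}
Let $\Gamma$ be a product of general linear groups. Let $H\subset H'$ be closed connected subgroups that contain the diagonal torus and stabilize $U$. If $X(H',U)$ is paved, then so is $X(H,U)$.
\end{lemma}

\begin{proof}
The group $H'$ is an extension of a product of general linear groups by a unipotent group. Hence $H'$-torsors over affine spaces are trivial, and it suffices to pave $H'/H$. The roots of $H$ define a preorder on the basis vectors. Extending it to a total preorder with the same equivalence classes gives a parabolic subgroup $P^*\supset H$ with the same Levi factor as $H$. Put $H''=(H'\cap P^*)R_u(H')$. Then $H'/H''$ is a partial flag variety, $H''/H$ is an affine space, and $H'/H\to H'/H''$ is trivial over each Schubert cell.
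\end{proof}

\section{Reduction to seven distinguished orbits}\label{s3}

We consider gradings $\g=\bigoplus_{j\in\mathbb Z}\g_j$ with the center in degree $0$. We write $L$ and $Q$ for the connected subgroups with Lie algebras $\g_0$ and $\g_{\geq0}$. Theorem \ref{main} will follow from the next statement, in which $\Gamma=L$ and $V=\g_2$.

\begin{proposition}\label{graded}
Let $e\in\g_2$ be generic, let $P\subset L$ be parabolic, and let $U\subset\g_2$ be $P$-stable. Then $X(P,U)$ is paved.
\end{proposition}

\subsection{Proposition \ref{graded} implies Theorem \ref{main}}
The following lemma is a form of an argument found in \cite{DLP,GKM,Pr}.

\begin{lemma}\label{tower}
Let $x\in\g_n$ with $n\geq0$, and assume that $[x,\g_j]=\g_{j+n}$ for all $j\geq1$. Let $\cO$ be a $Q$-orbit in $G/P$. Then $\cP_{x,\ii}\cap\cO$ is an iterated affine bundle over $\{gP_0\in L/P_0:g^{-1}\cdot x\in\ii_0\}$, for some parabolic subgroup $P_0\subset L$ and some $P_0$-stable subspace $\ii_0\subset\g_n$.
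\end{lemma}

\begin{proof}
After conjugating $(P,\ii)$, we may assume that $\cO=Q/(Q\cap P)$ and that $P$ contains a maximal torus of $L$. Then $\mathfrak p$ and $\ii$ are graded. Put
\[\cO_j=Q/(Q\cap P)\exp(\g_{>j}),\]
and let $Y_j\subset\cO_j$ be defined by $g^{-1}\cdot x\in\ii+\g_{>n+j}$. The variety $Y_0$ has the stated form, with $P_0=L\cap P$ and $\ii_0=\ii\cap\g_n$. For large $j$ we have $Y_j=\cP_{x,\ii}\cap\cO$.

The map $\cO_j\to\cO_{j-1}$ is an affine bundle with fiber $\g_j/(\mathfrak p\cap\g_j)$. Over a point of $Y_{j-1}$, the variety $Y_j$ is given by affine linear equations. Their linear part is induced by $\mathrm{ad}\,x':\g_j\to\g_{n+j}/(\ii\cap\g_{n+j})$ for some $x'\in L\cdot x$, so it is surjective. Hence $Y_j\to Y_{j-1}$ is an affine bundle.
\end{proof}

Let $x=s+e$ be the Jordan decomposition. Apply the lemma with $n=0$ to a grading for which $\g_0$ is the centralizer of $s$. This reduces Theorem \ref{main} to the case where $s$ is central. If $\cP_{x,\ii}\neq\emptyset$, the closed set $G\cdot\ii$ then contains $s+ce$ for all $c\neq0$, so it contains $s$. Thus $s\in\ii$ and $\cP_{x,\ii}=\cP_{e,\ii}$. Now apply the lemma with $n=2$ to the Dynkin grading of $e$. Since $e$ is generic in $\g_2$, Proposition \ref{graded} gives the theorem.

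\subsection{First reductions of Proposition \ref{graded}}
Write $X=X(P,U)$; this variety is smooth and projective. We use induction on the semisimple rank. As $U$ is a sum of root spaces, $X$ is a product over the simple factors. So we may assume that $\g$ is simple.

Suppose that a one-dimensional torus $S\subset L$ fixes $e$. Then $e$ is generic in $\g_2^S$, and $X^S$ is a disjoint union of varieties of the same kind for $Z_G(S)$. We conclude by induction and (P3).

Suppose that there is no such torus. Let $h_0\in\g$ define the grading, and choose a standard triple $(e,h,f)$ with $h\in\g_0$ and $f\in\g_{-2}$. The element $h_0-h\in\g_0$ is semisimple and centralizes $e$, so it is zero. Thus the grading is the Dynkin grading. The centralizer of the triple lies in $L$, so $e$ is distinguished.

Since $g^{-1}\cdot e\in\g_{\geq2}$ forces $g\in Q$, we have $X\cong\cP_{e,\ii}$ for the parabolic subgroup $P\exp(\g_{>0})$ and the subspace $\ii=U\oplus\g_{>2}$. If $\g$ is classical, $X$ is therefore paved by Fresse's theorem.

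\subsection{Exceptional types}\label{seven}
The space $\g_2$ is the direct sum of irreducible $L$-modules $V_\alpha$, one for each simple root $\alpha$ with label $2$ in the weighted Dynkin diagram. We have $U=\bigoplus(U\cap V_\alpha)$. If $U\supset V_\alpha$, then $X$ is a variety of the same kind for the Levi subalgebra obtained by deleting $\alpha$, and induction applies. So we may assume that
\begin{equation}\label{proper}
U\not\supset V_\alpha\quad\text{for all }\alpha.
\end{equation}

We use the tables in \cite[\S8.4]{CM}, with Bourbaki's numbering. For $E_8(b_4)$ and $E_8(b_5)$, the module $V_{\alpha_8}$ is a line, so $X$ is empty. For all other distinguished orbits except the seven below, the nodes labelled $0$ are pairwise nonadjacent and no more numerous than those labelled $2$. Then $\dim L/P\leq\dim\g_2/U$, so $X$ is finite.
\[
\begin{array}{lll}
\text{orbit}&\text{labels}&\g_2\\ \hline
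F_4(a_3)&0200&\Hom(\C^2,S^2\C^3)\\
E_7(a_4)&2002002&\C^2\oplus\Hom(\C^2\otimes\C^2,\C^3)\oplus\Hom(\C^3,\C)\\
E_7(a_5)&0002002&\Hom(\C^3\otimes\C^2,\C^3)\oplus\Hom(\C^3,\C)\\
E_8(a_5)&20020020&\C^2\oplus\Hom(\C^2\otimes\C^2,\C^3)\oplus\Hom(\C^3,\C^2)\\
E_8(a_6)&00020020&\Hom(\C^3\otimes\C^2,\C^3)\oplus\Hom(\C^3,\C^2)\\
E_8(b_6)&00020002&\Hom(\C^3\otimes\C^2,\C^4)\oplus\Hom(\C^4,\C)\\
E_8(a_7)&00002000&\Hom(\C^4,\wedge^2\C^5)
\end{array}
\]
In these cases we replace $L$ by the evident product of general linear groups, so that a point of $L/P$ is a tuple of partial flags. By (P2) we may take $P$ to be the stabilizer of $U$. This means that \emph{we omit every member of a flag that is not needed to write the conditions defining $X$.}

\section{Configurations attached to a pencil of conics}\label{s4}

This section paves some varieties needed for $E_8(a_7)$, and settles $F_4(a_3)$ on the way.

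\subsection{Notation}
Let $\dim K=3$ and $\dim D=2$, and let $q:D\to S^2K^*$ be generic. The conics $C_t\subset\PP(K)$, $t\in\PP(D)$, pass through four base points in general position. Three of them are pairs of lines, and the others are smooth. Fix a base point $s$. We write each singular conic as $\Lambda\cup\Lambda'$ with $s\in\Lambda$, and we call its node $n$.

The line through two points $u,v$ is written $(uv)$. A line $\ell\ni u$ is \emph{tangent} to $C_t$ at $u$ if $q_t(u,\ell)=0$. In particular, every line through a node is tangent there.

The surface $\Sigma=\{(t,u):u\in C_t\}$ is the blow-up of $\PP(K)$ at the base points. The sum of the four exceptional curves has local equation $g(u):=q_{t'}(u)=0$, where $t'\neq t$.

Let $u$ be a smooth point of $C_t$. The points $v\in C_t\setminus u$ with $(uv)\not\subset C_t$ correspond to the nontangent lines through $u$, and so they form an affine line. In particular,
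\[\Sigma^\circ=\{(t,u)\in\Sigma:u\neq s,\ (su)\not\subset C_t\}\]
is an $\A^1$-bundle over $\PP(D)$.

\subsection{Two and three points on a conic}
For a point $u$ of a line $\ell$, let $u^*$ be a nonzero linear form on $\ell$ vanishing at $u$. Put
\begin{align*}
Y&=\{(t,u,v):u,v\in C_t,\ u\neq v\},\\
Y'&=\{(t,u,v,\ell):(t,u,v)\in Y,\ \ell\text{ is tangent to }C_t\text{ at }v\},\\
M&=\{(t,u,v,\ell,z):(t,u,v)\in Y,\ u,z\in\ell,\ v\notin\ell,\ q_t|_\ell\in\C\,u^*z^*\}.
\end{align*}
Exchanging $u$ and $z$ is an automorphism of $M$.

\begin{lemma}\label{YM}
{\rm(a)} The varieties $Y$, $Y'$, $M$ are paved. So is the subvariety of $M$ where $u$ is a base point.

{\rm(b)} Let $\mathcal E$ be a rank two bundle on $M$. Let $\sigma$ be a map from $\mathcal E$ to a line bundle, whose zero scheme is defined by $u=z$ and $g(u)=0$. Then the variety $M'\subset\PP(\mathcal E)$ of lines killed by $\sigma$ is paved.
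\end{lemma}

\begin{proof}
(a) Partition $Y$ as follows. In $Y_1,Y_2,Y_4,Y_5$ the conic is singular, so each of these sets has three components, and we describe one of them.
\[
\begin{array}{ll}
Y_1:\ u=n,\ v\in\Lambda\setminus n;\qquad&Y_4:\ u\in\Lambda\setminus s,\ v\in\Lambda'\setminus n;\\
Y_2:\ u\in\Lambda\setminus n,\ v\in\Lambda\setminus u;\qquad&Y_5:\ u\in\Lambda'\setminus n,\ v\in\Lambda'\setminus u;\\
Y_3:\ u=s,\ (uv)\not\subset C_t;&Y_6:\ (t,u)\in\Sigma^\circ,\ (uv)\not\subset C_t.
\end{array}
\]
The set $Y_1$ is closed. Adding $Y_2,\dots,Y_5$ amounts to adding the closed sets $\{u,v\in\Lambda\}$, $\{u=s\}$, $\{u\in\Lambda\}$, $\{u,v\in\Lambda'\}$. So this is an $\alpha$-partition. The sets $Y_3$ and $Y_6$ are $\A^1$-bundles over $\PP(D)$ and $\Sigma^\circ$, and the components of the others are affine spaces. Thus $Y$ is paved.

The point $v$ can be a node only in $Y_2$ and $Y_5$. Over each component of these, $Y'$ consists of the closed cell $\{\ell=(uv)\}\cong\A^2$ and the cell $\{v=n,\ \ell\neq(uv)\}\cong\A^2$. Over the other $Y_i$, the map $Y'\to Y$ is an isomorphism. Thus $Y'$ is paved.

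We now describe $M$ over each $Y_i$, giving the closed piece first.
\begin{itemize}
\item Over $Y_1$: either $z=n$, or $\ell=\Lambda'$ and $z\neq n$. Both pieces are $\A^2$.
\item Over $Y_2$ and $Y_5$: $z$ is the point where $\ell$ meets the component not containing $u$. We get $\A^3$.
\item Over $Y_4$: either $z=\ell\cap\Lambda'$, or $\ell=\Lambda$ and $z\neq n$. Both pieces are $\A^3$.
\item Over $Y_3$ and $Y_6$: locally there are coordinates with $u=[1:0:0]$, $v=[0:1:0]$, and $q_t=x_1x_2+\delta x_3^2$, where $\delta=0$ exactly when $C_t$ is singular. Write $\ell=\{x_2=\eta x_3\}$ and $z=[\xi:\eta\mu:\mu]$. The equation of $M$ is $\eta\xi+\delta\mu=0$. The piece $\xi=0$, where $z$ lies on the tangent at $v$, is an $\A^1$-bundle over $\{\delta=0\}$, a union of three affine spaces. The piece $\xi\neq0$ is a line bundle $\mathcal N$ over $Y_i$, with fiber coordinate $\mu/\xi$ and zero section $\{z=u\}$.
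\end{itemize}
Thus $M$ is paved. The subvariety $\{u=s\}$ is the preimage of $Y_3$ and of three affine lines in $Y_2$, so it is paved too. This suffices, since $s$ was any base point.

(b) The map $\sigma$ vanishes only in the second pieces over $Y_3$, $Y_4$, $Y_6$. Over all other pieces, $M'\to M$ is an isomorphism.

On the second piece over $Y_4$, the zero scheme of $\sigma$ is a point in the $(u,z)$-plane times the $v$-line. The preimage of this piece is $\A^1\times\mathrm{Bl}_0\A^2$.

On the second piece over $Y_3$ we have $g=0$, so $\sigma$ is $\mu/\xi$ times a nowhere vanishing map. The kernel of the latter gives a closed copy of $\mathcal N$. Its complement is an $\A^1$-bundle over $Y_3$.

On the second piece over $Y_6$, the variety $M'$ is the blow-up of $\mathcal N$ along the divisor $\Delta=\{g=0\}$ of the zero section. It is the union of a closed copy of $\mathcal N|_\Delta$ and the total space of $\mathcal N(-\Delta)$ over $Y_6$. Each base point other than $s$ lies on $\Lambda$ for exactly one singular conic. So $\Delta$ is an $\A^1$-bundle over three affine lines, and both parts are paved.
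\end{proof}

\subsection{Coordinate subspaces}
Fix a basis $(\varepsilon_a,\varepsilon_b,\varepsilon_c)$ of $K$ and a basis $(d_1,d_2)$ of $D$. Let $R_1\supset R_2$ be graphs with loops on $\{a,b,c\}$. Let $U(R_1,R_2)$ be the space of pencils $q'$ such that $q'_{d_l}(\varepsilon_\alpha,\varepsilon_\beta)=0$ for all $\alpha\beta\in R_l$, $l=1,2$. Graphs are written up to renaming the vertices. We assume:
\begin{equation}\label{adm}
\text{each edge of $R_l$ has an end with a loop in $R_l$, and }R_1\neq\{aa,bb,ac,bc\}.
\end{equation}

\begin{lemma}\label{graphs}
Let $H\subset GL(K)\times GL(D)$ be a closed connected subgroup that contains the diagonal torus and stabilizes $U(R_1,R_2)$. Then $X(H,U(R_1,R_2))$ is paved, except possibly in the cases
\[
\mathrm{(i)}\ R_1=\{aa,bb,cc\},\ |R_2|\leq1;\qquad\mathrm{(ii)}\ R_1=\{aa,bb,ac\},\ R_2=\emptyset.
\]
\end{lemma}

\begin{proof}
The conics have no common tangent at a base point. So the variety is empty unless $R_2$ consists of loops, each of which requires a point to be a base point. By Lemma \ref{group}, we may take for $H$ the connected stabilizer of $U(R_1,R_2)$. A point of the variety then consists of $t$ (omitted if $R_1=R_2$) and of the points and lines named in the conditions. If $R_1=R_2$, the variety is finite. Otherwise, (\ref{adm}) leaves the following possibilities.
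\begin{itemize}
\item $R_1\supset\{aa,ab,ac\}$. The data are a singular conic, its node, and possibly components and base points. The variety is finite.
\item $R_1=\{aa,ab,bb\}$ or $\{aa,ab,bb,cc\}$. The data are a component of a singular conic, possibly base points on it, and possibly a point of the conic off that component. We get a disjoint union of points or of affine lines.
\item $R_1=\emptyset$, $\{aa\}$, or $\{aa,ac\}$. We get copies of $\PP^1$, or $\Sigma$, or the blow-up of $\Sigma$ at the three nodes.
\item $R_1=\{aa,bb\}$. We get $Y$, or four copies of $\Sigma\setminus\{u=s\}$. The latter is the union of three affine lines and $\Sigma^\circ$.
\item $R_1=\{aa,bb,ac\}$ and $R_2\neq\emptyset$. The data are $t$, a point $a\in C_t$, a tangent $\ell$ at $a$, and a point $b\in C_t\setminus\ell$. If $R_2=\{aa\}$, each component is a copy of $\Sigma^\circ$. If $R_2=\{aa,bb\}$, each component is $\A^1$. If $R_2=\{bb\}$, the part where $b=s$ is the union of the three affine lines $\{a=n,\ \ell\neq\Lambda\}$ and $\Sigma^\circ$.
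\item $R_1=\{aa,bb,cc\}$ and $R_2=\{aa,bb\}$. Each component is the preimage in $\Sigma$ of the complement of the line through two base points. This is $\A^2$ blown up at two points.\qedhere
\end{itemize}
\end{proof}

A Borel-stable space of pencils has the form $U(R_1,R_2)$, where $R_1$ and $R_2$ are order ideals of pairs. Then (\ref{adm}) holds, and (i), (ii) do not occur. This proves Proposition \ref{graded} for $F_4(a_3)$.

\section{Calculations for the orbit $E_8(a_7)$}\label{s5}

Let $\dim A=4$ and $\dim W=5$, and let $\omega:A\to\wedge^2W^*$ be generic. The variety $X$ consists of the pairs of flags $(A_\bullet,W_\bullet)$ such that
\[\omega(A_{m_{ij}})(W_i,W_j)=0\qquad(1\leq i<j\leq5).\]
Here $m_{ij}\in\{0,\dots,4\}$ is weakly decreasing in $i$ and in $j$. The goal of this section is the following.

\begin{proposition}\label{a7}
For every choice of $(m_{ij})$, the variety $X$ is paved.
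\end{proposition}

\subsection{Projection from a form of rank two}\label{proj}
The forms of rank two have codimension $3$ in $\PP(\wedge^2W^*)$. So there is $p\in A$ such that $\omega(p)$ has a kernel $K$ of dimension $3$, and we may assume that $\omega$ is general among the maps with $\omega(p)(K,W)=0$. Write $A=\C p\oplus F$ and $W=K\oplus D$. The map $F\to\wedge^2K^*$ is bijective. We use it to identify $F$ with $K$, so that
\[\omega(f)(k,k')=\det(f,k,k').\]
For $d\in D$, the map $(f,k)\mapsto\omega(f)(k,d)$ is a bilinear form on $K$. Replacing $d$ by $d+\phi(d)$, with $\phi\in\Hom(D,K)$, adds to it the arbitrary alternating form $\det(\cdot,\cdot,\phi(d))$. We choose $D$ so that these bilinear forms are symmetric. They make up a generic pencil $q$, to which Section \ref{s4} applies.

Let $Q'\subset GL(A)\times GL(W)$ be the stabilizer of $(\C p,K)$. A $Q'$-orbit of pairs of complete flags consists of the flags defined by the bases
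\[p,\quad f_i+\psi(f_i)p\qquad\text{and}\qquad k_j,\quad d'_l=d_l+\phi(d_l),\]
shuffled in a prescribed way. Here $(f_i)$, $(k_j)$, $(d_l)$ run over the bases of $F$, $K$, $D$, while $\psi\in F^*$ and $\phi\in\Hom(D,K)$. We record the shuffle in $W$ by a word such as $dkdkk$.

A $Q'$-orbit $\cO\subset L/P$ is the image of such an orbit. It is a vector bundle over the variety of induced flags $F_\bullet$, $K_\bullet$, $t=D_1$, some members of which may be omitted. Its fiber is the sum of a quotient of $F^*$ and a quotient of $\Hom(D,K)$.

If two basis vectors $w,w'$ of $W$ occupy the positions $i<j$, in either order, let $\bar m(w,w')$ be the dimension of the image of $A_{m_{ij}}$ in $F$. The equations of $X\cap\cO$ are of three kinds.
\begin{itemize}
\item[(E0)] The pairs $(k_j,k_{j'})$ give equations $\det(F_i,K_j,K_{j'})=0$. These are either inconsistent, or equivalent to some of the conditions $F_1\subset K_2$, $F_2=K_2$, $F_1=K_1$.
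\item[(E1)] The pairs $(k_j,d'_l)$ give $\beta_l(F_i,K_j)=0$ for $(i,j)\in S_l$, where
\[\beta_l=q_{d_l}+\det(\cdot,\cdot,\phi(d_l)),\qquad S_l=\{(i,j):1\leq i\leq\bar m(k_j,d'_l)\}.\]
The sets $S_1\supset S_2$ are order ideals of $\{1,2,3\}^2$.
\item[(E2)] The pair $(d'_1,d'_2)$ gives $\omega(A_m)(d'_1,d'_2)=0$ for some $m$. Recall that $\omega(p)(d'_1,d'_2)\neq0$. So this is impossible if $p\in A_m$, and otherwise it just determines $\psi$ on $F_m$.
\end{itemize}
Assume that $X\cap\cO\neq\emptyset$. Note that (E1) is an affine linear system in $\phi$. Consider a locally closed set of triples $(F_\bullet,K_\bullet,t)$ on which (E0) holds and this system has constant rank. Over such a set, $X\cap\cO$ is an iterated affine bundle over the locus where (E1) is solvable.

\subsection{Stratification by relative position}
Both $F_\bullet$ and $K_\bullet$ are flags in $K$. Their relative position gives an $\alpha$-partition of $X\cap\cO$, whose pieces we call \emph{strata}.

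Fix a relative position, and take a basis $(\varepsilon_a,\varepsilon_b,\varepsilon_c)$ adapted to both flags. Then (E1) says that the entries of $\beta_l$ in a certain set $\tilde S_l$ vanish. This set is obtained from $S_l$ by permuting rows and columns. Let $R_l$ be the graph of the pairs $\alpha\beta$ such that both $(\alpha,\beta)$ and $(\beta,\alpha)$ lie in $\tilde S_l$. The alternating part of $\beta_l$ is arbitrary. So (E1) has constant rank, and it is solvable exactly when $q_{d_l}(\varepsilon_\alpha,\varepsilon_\beta)=0$ for all $\alpha\beta\in R_l$. Hence a nonempty stratum is an iterated affine bundle over $X(H,U(R_1,R_2))$, where $H$ is the stabilizer of $(F_\bullet,K_\bullet,t)$.

Call $\{(i,j):i+j\leq4\}$ the \emph{staircase}.

\begin{lemma}\label{stair}
Condition {\rm(\ref{adm})} holds. Cases {\rm(i)} and {\rm(ii)} of Lemma \ref{graphs} occur only if $S_1$ is the staircase.
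\end{lemma}

\begin{proof}
The rows of $\tilde S_l$ are nested. So if $\tilde S_l$ contains $(\alpha,\beta)$ and $(\gamma,\delta)$, it contains $(\alpha,\delta)$ or $(\gamma,\beta)$. It follows that each edge has a loop at one end. It also follows that $ac,bc\in R_1$ and $cc\notin R_1$ imply $ab\in R_1$. This proves (\ref{adm}).

In cases (i) and (ii), the set $S_1$ contains the graph of a permutation, so it contains the staircase. It also has at most six elements.
\end{proof}

So $X\cap\cO$ is paved unless $S_1$ is the staircase.

\subsection{The staircase}\label{staircase}
Assume that $S_1$ is the staircase. Then $F_\bullet$ and $K_\bullet$ are complete flags, and $t$ is present unless $S_2=S_1$. Put $x=K_1$ and $y=F_1$, viewed as points of $\PP(K)$ or as vectors spanning them. The equations on $\beta_1$ are
\begin{equation}\label{beta}
\beta_1(y,K)=\beta_1(K,x)=\beta_1(F_2,K_2)=0.
\end{equation}
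Apart from two positions with $x=y$, the relative positions are
\[
\begin{array}{ll}
\mathrm{I}:\ x\notin F_2,\ y\notin K_2;\qquad&\mathrm{II}:\ x\notin F_2,\ y\in K_2;\\
\mathrm{III}:\ x\in F_2,\ y\notin K_2;&\mathrm{IV}:\ x\neq y,\ F_2=K_2.
\end{array}
\]
We write $ij$ for $(i,j)$, and we denote an order ideal by listing its maximal elements between angle brackets. Lemma \ref{graphs} paves every stratum except the following:
\begin{itemize}
\item position I, if $S_2$ contains at most one of $13$, $22$, $31$;
\item position II, if $S_2\subset\sh{21}$;
\item position III, if $S_2\subset\sh{12}$.
\end{itemize}
We merge these with other strata in two ways.

\medskip\noindent
\emph{The union of {\rm I} and {\rm II}.} Here $x\notin F_2$. Put $z=F_2\cap K_2$, so that $K_2=(xz)$. The equation $\beta_1(K,x)=0$ requires $x\in C_t$, and it fixes the alternating part of $\beta_1$ on $F_2\wedge x$. The rest of (\ref{beta}) says that $\beta_1|_{F_2}\in\C\,y^*\otimes z^*$. This is solvable, in a unique way, exactly when $q_t|_{F_2}\in\C\,y^*z^*$. So (\ref{beta}) has constant rank, and its locus of solvability is $M$, with $(u,v,\ell)=(y,x,F_2)$.

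In the same way, $\beta_2(y,x)=0$ and $\beta_2(F_2,x)=0$ involve only the alternating part on $F_2\wedge x$, and they are always solvable. The equations $\beta_2(y,F_2)=0$ and $\beta_2(F_2,z)=0$ involve only the alternating part on $F_2$. They are solvable exactly when $y$, respectively $z$, is a base point. By Lemma \ref{YM}\,(a), the union of I and II is therefore paved if (E0) is vacuous and $S_2$ is one of
\begin{equation}\label{list}
\emptyset,\quad\sh{11},\quad\sh{21},\quad\sh{13},\quad\sh{13,21},\quad\sh{22}.
\end{equation}

\medskip\noindent
\emph{The union of {\rm II} and {\rm IV}.} Here $x\neq y$ and $K_2=(xy)$. The first two equations of (\ref{beta}) require $x,y\in C_t$, and they determine $\beta_1$. The third then says that $F_2$ is tangent at $y$. So the locus of solvability is $Y'$, with $(u,v,\ell)=(x,y,F_2)$. The equation $\beta_2(y,x)=0$ has rank one throughout. Hence this union is paved if $S_2\subset\sh{11}$.

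\medskip
Exchanging $F_\bullet$ with $K_\bullet$ and $\phi$ with $-\phi$ transposes the system (E1). So both constructions have transposed versions.

\begin{lemma}\label{AB}
The variety $X\cap\cO$ is paved, except possibly when $S_1$ is the staircase and one of the following holds:
\begin{itemize}
\item[(A)] {\rm(E0)} is vacuous and $S_2=\sh{12,21}$;
\item[(B)] {\rm(E0)} is the single condition $F_1\subset K_2$, and $S_2=\sh{21}$.
\end{itemize}
\end{lemma}

\begin{proof}
If $S_2$ contains two of $13$, $22$, $31$, all strata are paved. The same is true if (E0) includes $F_2=K_2$ or $F_1=K_1$. If (E0) is the condition $F_1\subset K_2$, only position II with $S_2\subset\sh{21}$ needs attention. Outside case (B), we merge it with IV.

It remains to treat the case where (E0) is vacuous and $S_2$ contains at most one of $13$, $22$, $31$. Outside case (A), either $S_2$ or its transpose is in the list (\ref{list}), and we may assume the former. The open set formed by I and II is paved. If $S_2\subset\sh{11}$, we merge III with IV. For the other members of the list, III is paved by itself.
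\end{proof}

\subsection{The four remaining varieties}
In both (A) and (B) we have $\bar m(k_2,d'_1)=\bar m(k_1,d'_2)=2>\bar m(k_1,k_2)$. By monotonicity, $d'_1$ precedes $k_1$ and $d'_2$ precedes $k_2$. Comparing $\bar m(k_2,d'_2)$ with $\bar m(k_1,k_2)$ shows that the word is $ddkkk$ in (A) and $dkdkk$ in (B).

By (E2), we have $p\notin A_{m_{12}}$ in (A) and $p\notin A_{m_{13}}$ in (B). So we can read off the $m_{ij}$ from $\bar m$:
\[
m_{14}=m_{23}=2,\quad m_{15}=m_{24}=1,\quad m_{25}=m_{34}=0,\quad m_{12}\in\{3,4\},\quad m_{13}\in\{2,3\}.
\]
Case (A) occurs only if $m_{12}=m_{13}=3$. On the orbits in question, $p\notin A_2$, and $p\notin A_3$ whenever $m_{12}$ or $m_{13}$ equals $3$.

For these four varieties we also merge $Q'$-orbits. If we forget some members of the flags, the preimages in $X$ of the $Q'$-orbits still form an $\alpha$-partition. In each case one piece $\Omega$ of this partition will contain all the orbits of type (A) or (B). By Lemma \ref{AB}, it suffices to pave $\Omega$.

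\medskip\noindent
\emph{Case $(m_{12},m_{13})=(3,3)$.} Forget $W_2$. The piece $\Omega$ is given by $p\notin A_3$ and the two words $ddkkk$, $dkdkk$. Its closed subset $\{x\in F_2\}$ is a union of paved strata, since $21\in S_2$ for both words.

On the open subset $\{x\notin F_2\}$, first impose all the conditions except $\omega(A_1)(W_2,W_4)=0$. They can be written without $W_2$. They consist of (\ref{beta}), the equation $\beta_2(F_2,x)=0$, and (E2). They determine the variables $\phi(d_1)\in K$, $\phi(d_2)\in K/K_1$, and $\psi$. By Section \ref{staircase}, they define a copy of $M$.

The last condition says that $W_2/W_1$ is killed by the form $\sigma=\omega(A_1)(\cdot,z)$ on $W_3/W_1$. Up to sign, the values of $\sigma$ on $x$ and $d'_2$ are $\det(y,x,z)$ and $\beta_2(y,z)$. The first is an equation for $y=z$. Modulo the first, the second is a unit times $g(y)$. So Lemma \ref{YM}\,(b) applies.

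\medskip\noindent
\emph{Case $(m_{12},m_{13})=(4,2)$.} Here $A_3$ is omitted. Forget $W_3$. The piece $\Omega$ is given by $p\notin A_2$ and the two words $dkdkk$, $dkkdk$. Its closed subset $\{x=y\}$ is a union of paved strata.

Assume that $x\neq y$. The conditions that do not involve $W_3$ are $y\in K_2$, (\ref{beta}), $\beta_2(y,x)=0$, and (E2). They determine $\phi(d_1)\in K$, $\phi(d_2)\in K/K_2$, and $\psi|_{F_2}$. So they define a copy of $Y'$, with $(u,v,\ell)=(x,y,F_2)$.

The remaining condition is $\omega(A_2)(W_2,W_3)=0$. It says that $W_3/W_2$ is killed by the form $\omega(a)(x,\cdot)$ on $W_4/W_2=\langle y,d'_2\rangle$, where $a\in A_2\setminus A_1$. This form vanishes on $y$ exactly when $F_2=(xy)$. It vanishes identically exactly when, in addition, $x$ is a base point.

It follows that $\Omega\cap\{x\neq y\}\to Y$ is an isomorphism over each of $Y_1$, $Y_3$, $Y_4$, $Y_6$. The preimage of a component of $Y_2$ or $Y_5$ has the following $\alpha$-partition:
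\begin{enumerate}
\item $F_2=(xy)$ and $y\in W_3$. This is $\A^2$.
\item $F_2=(xy)$ and $y\notin W_3$. Then $x$ is one of two base points, and we get two copies of $\A^2$.
\item $F_2\neq(xy)$. Then $y=n$ and $W_3$ is determined, and we get $\A^2$.
\end{enumerate}
So $\Omega$ is paved.

\medskip\noindent
\emph{Case $(m_{12},m_{13})=(4,3)$.} Forgetting $A_3$ maps $X$ to the variety of the previous case. Let $\Omega$ be the preimage of the piece considered there. Again the subset $\{x=y\}$ is paved.

For $x\neq y$, the line $A_3/A_2$ must be killed by the form $\omega(\cdot)(d'_1,w)$ on $A/A_2$, where $w\in W_3\setminus W_2$. This form is nonzero on $p$ unless $y\in W_3$. If $y\in W_3$, it vanishes identically exactly when $\beta_1(K,y)=0$, which means that $y$ is a node. So forgetting $A_3$ is an isomorphism over all the sets above except those of type (1). Each of these is replaced by the closed cell $\{p\in A_3\}\cong\A^2$ and the cell $\{p\notin A_3,\ y=n\}\cong\A^2$.

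\medskip\noindent
\emph{Case $(m_{12},m_{13})=(3,2)$.} Forget $W_3$. The piece $\Omega$ is given by $p\notin A_3$ and the words $dkdkk$, $dkkdk$. Both $\omega(p)$ and $\omega(A_3)$ vanish on $W_2\times W_2$, hence so does $\omega(A)$. Forgetting $A_3$ therefore makes $\Omega$ an $\A^1$-bundle over the piece paved in the case $(4,2)$.

\medskip
This proves Proposition \ref{a7}.

\section{Calculations for the remaining orbits}\label{s6}

To finish the proof of Theorem \ref{main}, it remains to show the following.

\begin{proposition}\label{rest}
Under assumption {\rm(\ref{proper})}, the variety $X$ is paved for the orbits $E_7(a_4)$, $E_7(a_5)$, $E_8(a_5)$, $E_8(a_6)$, and $E_8(b_6)$.
\end{proposition}

\subsection{Notation}
In each case, $e$ consists of a map $\tau:E\otimes D\to F$ with $\dim D=2$ and a surjection $\pi:F\to\bar F$. If $\dim E=2$, it also includes a vector of $E$. The dimensions are given in Section \ref{seven}. We write $\tau$ as a product. For $a\geq b$, put
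\[[ab]=E_a\otimes D_1+E_b\otimes D.\]
The conditions on $\tau$ are $\tau(M_j)\subset F_j$, where $M_1\subset M_2\subset\cdots$ are subspaces of the form $[ab]$. If $\dim\bar F=2$, we write $\kappa=\ker\pi$, and $N$ denotes the line of the flag in $\bar F$.

\subsection{The orbit $E_7(a_5)$}
We deduce this case from Proposition \ref{a7}. In the notation of Section \ref{s5}, consider the pairs $(A_3,W_3)$ such that $\omega(A_3)(W_3,W_3)=0$. They form a finite set, since its codimension $9$ equals the dimension of the ambient variety. The set is not empty: for $C_t=\Lambda\cup\Lambda'$, take $A_3=\C p+\Lambda$ and $W_3=\Lambda+t$.

Fix such a pair, with stabilizer $P_0$. Let $U_0$ be the space of maps $A\to\wedge^2W^*$ that satisfy the same condition. Then $P_0\cdot\omega$ is dense in $U_0$. The group $P_0$ acts through its Levi quotient on the quotient
\[(A_3\otimes W_3\otimes W/W_3)^*\oplus(A/A_3\otimes\wedge^2W_3)^*\]
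of $U_0$. This is the representation attached to $E_7(a_5)$, with $F=W_3^*$. Pull $P$ and $U$ back to $P_0$ and $U_0$. We obtain a variety of type $E_8(a_7)$ that maps to the finite set above, with $X$ as a fiber. So $X$ is paved.

\subsection{The orbits $E_7(a_4)$ and $E_8(a_5)$}
Here $\tau$ is the multiplication of binary linear forms. By (\ref{proper}), the line $E_1$ is spanned by the given vector. If $M_2\subset[11]$, the conditions involve only the generic pair of maps $E_1\otimes D\to F\to\bar F$. Then $X$ is paved by Proposition \ref{graded} in type $A$.

Otherwise $F_2=ED_1$. The fibers of $X\to\PP(D)$ are paved by (P4), so we may assume that this map is onto. The only condition on $\pi$ is then $\pi(F_1)=0$ for $E_7(a_4)$, and $\pi(F_1)\subset N$ for $E_8(a_5)$. For $E_7(a_4)$, or if $M_1\neq0$, all flags are determined by $D_1$, and $X\cong\PP^1$. In the remaining case, $X$ is the blow-up of the ruled surface $\{(D_1,F_1):F_1\subset ED_1\}$ at the two points where $F_1=\kappa$.

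\subsection{The orbit $E_8(a_6)$}
We may take $E=F=\C^3$ and $\kappa=\C(1,1,1)$. The space $D\subset\C^3$ is the plane of vectors with sum zero, and $\tau$ is the coordinatewise product.

The map $\bar\tau=\pi\tau$ is a generic tensor of format $3\times2\times2$. So it can also be identified with the $SL_2$-equivariant contraction $S^2\C^2\otimes\C^2\to\C^2$. In these terms:
\begin{itemize}
\item $\bar\tau([10])=0$ if and only if $E_1=D_1^2$;
\item $\bar\tau([20])\neq\bar F$ if and only if $D_1^2\subset E_2$;
\item $\bar\tau([11])\neq\bar F$ if and only if $E_1=\ell^2$ for a line $\ell$, and then $\bar\tau([11])=\ell$;
\item $\bar\tau([30])=\bar\tau([22])=\bar F$.
\end{itemize}
By (\ref{proper}), there are three cases.

\medskip\noindent
\emph{Case 1: the conditions include $F_1=\kappa$.} The other conditions then involve only $\bar\tau$. A torus of $SL_2$ acts on $X$ with finitely many fixed points, and (P3) applies.

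\medskip\noindent
\emph{Case 2: the only condition on $\pi$ is $\pi(F_2)\subset N$.} Then $\kappa\subset F_2$. If $M_1=0$, the line $F_1$ is omitted, and we argue as in Case 1.

If $M_1\supset[11]$, then $E_1=F_1$ is a coordinate line and $F_2=F_1+\kappa$. We apply (P4) to the pair $(E_2,D_1)$.

If $M_1=[20]$, then some coordinate vanishes on $D_1$, and $E_2$ contains the corresponding coordinate line. The plane $E_2$ determines $F_1$ and $F_2$. It also determines $E_1$ if that member is present, for then $M_2\supset[11]$. So $X$ is closed in three copies of $\PP^1$.

It remains to treat $M_1=[10]$. The closed subset $\{F_1=\kappa\}$ is paved as in Case 1. Where $F_1\neq\kappa$ and $\bar\tau([10])=0$, we must have $\tau([10])=0$. This leaves three choices of $(E_1,D_1)$. For each of them, $F_1$ gives an $\A^1$-bundle over a variety of pairs $(E_2,N)$ to which (P4) applies.

Where $\bar\tau([10])\neq0$, we have $F_1=\tau([10])$ and $F_2=F_1+\kappa$. Moreover $E_2=E_1+D_1^2$ if $E_2$ is present. So this open set is $\{(E_1,D_1):E_1\neq D_1^2\}$ or $\{(\ell,D_1):\ell\neq D_1\}$. Each is the complement of a section in a projective bundle over $\PP^1$, hence is paved.

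\medskip\noindent
\emph{Case 3: the only condition on $\pi$ is $\pi(F_1)\subset N$.} Let $X'$ be the smooth projective variety defined by the conditions on $\tau$ alone, with $F_1$ retained. Then $X=X'\times_{\PP(F)}\mathrm{Bl}_\kappa\PP(F)$. We apply Lemma \ref{plane} with $\Delta=\{x_2=x_3\}$. The fiber over $\kappa$ is paved by Case 1.

Let $\C^*$ act on $X'$ by scaling the first coordinate of $E$ and of $F$. A point lies over $\Delta$ if and only if its limit does. By (P3), it suffices to pave the parts of the fixed locus over $\Delta$ and over its complement.

The fixed locus is a disjoint union of varieties $Z$ of triples $(\ell,D_1,\ell')$, with some entries possibly omitted. Here $\ell\subset E$ and $\ell'\subset F$ are lines in $\C^2=\{x_1=0\}$. On each $Z$, either $F_1$ is the first coordinate line, which lies on $\Delta$, or $F_1=\ell'$. The equations of $Z$ are Borel-stable conditions on the product $\C^2\otimes D\to\C^2$, possibly together with $x_1(D_1)=0$. There are three possibilities.
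\begin{itemize}
\item There is no condition on the product. Then $Z$ is a product of projective lines.
\item The only such condition is $\ell D_1\subset\ell'$. If $D_1$ is fixed, $\ell'$ identifies $Z$ with $\PP^1$. Otherwise $Z$ is the blow-up of $\{(\ell,\ell')\}$ at the two points where $\ell=\ell'$ is a coordinate line.
\item One of $\ell D\subset\ell'$, $\C^2D_1\subset\ell'$, $\ell D_1=0$ is imposed. Then two of the three entries take finitely many values, and $Z$ is a disjoint union of points and lines.
\end{itemize}
In each case $Z$, its subset $\{\ell'=\C(0,1,1)\}$, and the complement of this subset are paved.

\subsection{The orbit $E_8(b_6)$}
Here $D$, $E$, $F$ are the spaces of binary forms in $x,y$ of degrees $1$, $2$, $3$, and $\tau$ is multiplication. We write $\lambda$ for $\pi$. We may assume that $\lambda(x^3)=\lambda(y^3)=1$ and $\lambda(x^2y)=\lambda(xy^2)=0$. The condition on $\lambda$ is $\lambda(F_k)=0$ for some $k\in\{1,2,3\}$.

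For a line $\ell\subset D$, put $\ell^\perp=\{f\in E:\lambda(\ell f)=0\}$. This is a plane different from $\ell D$. The intersection of all these planes is the line $\kappa:=\C xy$.

The map $\tau$ is injective on $[10]$, $[20]$, $[30]$, and $[11]$. For the other proper subspaces we have:
\begin{itemize}
\item $\dim\tau([21])=3$, unless $E_2=\ell D$ and $E_1=\ell D_1$ for some $\ell$, in which case $\tau([21])=\ell D_1D$;
\item $\tau([22])=F$, unless $E_2=\ell D$, in which case $\tau([22])=\ell E$;
\item $\tau([31])=F$ unless $E_1\subset D_1D$, and $\tau([32])=F$ unless $E_2=D_1D$; in both exceptional cases the image is $D_1E$.
\end{itemize}
So we may assume that $M_1\subset[10]$, $M_2\subset[21]$, and $M_3\subset[32]$. The following five cases are exhaustive.

\medskip\noindent
\emph{Case 1: $M_3\subset[30]$ or $M_3=[11]$.} Partition the variety of pairs $(E_\bullet,D_1)$ by the position of $E_\bullet$ relative to the flag $\kappa\subset D_1^\perp$, or relative to $\kappa$ if $D_1$ is omitted. The pieces are paved, and Lemma \ref{constant} applies over each of them.

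\medskip\noindent
\emph{Case 2: $M_3\supset[31]$ and $M_2\subset[20]$.} Now $F_3=D_1E$, and $E_1\subset D_1D$ if $E_1$ is present. Let $E_1^0$ be the line $D_1D\cap D_1^\perp$. Partition the admissible pairs $(E_\bullet,D_1)$ into the sets
\[\{E_2=D_1^\perp\},\qquad\{E_1=E_1^0,\ E_2\neq D_1^\perp\},\qquad\{E_1\neq E_1^0\},\]
making no distinction that involves an omitted member. These sets are towers of $\A^1$- and $\PP^1$-bundles over $\PP(D)$, and Lemma \ref{constant} applies again.

\medskip\noindent
\emph{Case 3: $M_3=[22]$.} Write $E_2=\ell D$, $E_1=\ell\ell'$, $F_3=\ell E$, and $F_j=\ell F'_j$. The variety is empty if $k=3$. The conditions given by $M_1$ and $M_2$ do not involve $\ell$. They define a tower $X'$ of projective bundles, which parametrizes $(\ell',D_1,F'_1,F'_2)$ and carries an action of $SL_2$.

If $k=1$, then $X$ is the base change of $X'\to\PP(E)$ along
\[\{(\ell,F'_1):F'_1\subset\ell^\perp\}=\mathrm{Bl}_\kappa\PP(E).\]
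Apply Lemma \ref{plane} with $\Delta=\PP(xD)$. The diagonal torus has finitely many fixed points on $X'$. For one of its two directions, the preimages of $\Delta$ and of its complement are unions of attracting cells. The fiber over $\kappa$ is torus-stable. It is smooth because $\kappa$ lies in the open $SL_2$-orbit, so it is paved as well.

If $k=2$, then $F'_2=\ell^\perp$, and $X$ is the variety of admissible triples $(\ell,\ell',D_1)$ with $\lambda\tau(M_2)=0$. For $M_2=0$ it is $\PP^1$. For $M_2=[10]$ it is the blow-up of $\{(\ell,\ell')\}$ at the two points where $\ell\ell'=\kappa$. For larger $M_2$, two of the three entries have product $\kappa$, so $X$ is a disjoint union of points or lines.

\medskip\noindent
\emph{Case 4: $M_3\supset[31]$ and $M_2\supset[11]$, or $M_2=M_3=[21]$.} Here $E_1=\ell D_1$ and $F_2=\ell D_1D$, where $(\ell,D_1)$ ranges over $\PP^1\times\PP^1$ or over its diagonal. Each of $E_2$ and $F_3$ is determined or omitted. If $k\geq2$, then $\ell D_1=\kappa$ and $X$ is finite. If $k=1$ and $M_1=[10]$, then $X$ is closed in the curve $\{\lambda(\ell D_1^2)=0\}\cong\PP^1$. If $k=1$ and $M_1=0$, then $X$ is the diagonal or the blow-up of $\PP^1\times\PP^1$ at two points.

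\medskip\noindent
\emph{Case 5: $M_3=[21]$ and $M_2\neq[21]$.} Let $\cT$ be the variety of triples $(E_\bullet,D_1,F_3)$ with $\tau([21])\subset F_3$. Define subvarieties
\[\cT_{ab}=\{\lambda\tau([ab])=0\},\qquad\cT_*=\{F_3=\ker\lambda\}.\]
Let $\cZ$ be the variety of points of $\cT_{10}$ together with a plane $\Pi$ such that $E_1D_1\subset\Pi\subset F_3\cap\ker\lambda$.

\medskip\noindent
\emph{Claim:} The varieties $\cT_*$, $\cT_{11}$, $\cT_{20}$, $\cT\setminus\cT_{10}$, $\cT_{10}$, and $\cZ$ are paved.

\medskip
Assume the Claim. The part of $X$ over $\cT\setminus\cT_{10}$ is paved by Lemma \ref{constant}. To treat the part over $\cT_{10}$, put $\cZ'=\cZ$ if $M_2\subset[10]$, and $\cZ'=\cT_{ab}$ if $M_2=[ab]$ is $[11]$ or $[20]$.
\begin{itemize}
\item If $k=3$, then $X$ is a flag bundle over $\cT_*$.
\item If $k=2$, the closed subset $\{E_1D_1\subset F_2\}$ is $\cZ'$. Its complement is empty if $M_2\neq0$, and is an $\A^2$-bundle over $\cT_*$ if $M_2=0$.
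\item If $k=1$, the closed subset $\{F_1=E_1D_1\}$ is a flag bundle over $\cT_{10}$. On its complement, the plane $F_1+E_1D_1$ defines an $\A^1$-bundle over $\cZ'$.
\end{itemize}
So $X$ is paved.

\begin{proof}[Proof of the Claim]
On $\cT_*$ we have $E_1=\kappa$ and $E_2=D_1^\perp$, so $\cT_*\cong\PP^1$. The varieties $\cT_{11}$ and $\cT_{20}$ are smooth surfaces, being of the form $X(P,U)$. They are blow-ups at two points of the ruled surfaces $\{E_1=\kappa\}$ and $\{E_2=D_1^\perp\}$.

For the other three varieties we work over $\cS=\{(E_1,D_1)\}$. Let $\cS^0=\{E_1\subset D_1^\perp\}$. The rank three bundle $\tilde F=F/E_1D_1$ contains the line bundle $\mathcal B=E_1D/E_1D_1$. It also contains the plane bundle $ED_1/E_1D_1$, which over any cell is the kernel of a linear form $\gamma$. A point of $\cT$ is a plane $\tilde F_3\supset\mathcal B$ together with a line in $\tilde F_3\cap\ker\gamma$, namely $E_2D_1/E_1D_1$. A point of $\cZ$ lies over $\cS^0$ and has in addition a line in $\tilde F_3\cap\ker\lambda$.

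We first pave $\cS^0$ and $\cS\setminus\cS^0$ by cells $C$ with the following property. There are coordinates $(\gamma,\lambda',\nu)$ on $\tilde F|_C$, with $\lambda'=\lambda$ if $C\subset\cS^0$, in which $\mathcal B$ is spanned by a vector $(f_1,f_2,1)$; and the zero sets of $f_1$ and of $f_2$ are paved.

The variety $\cS\setminus\cS^0$ is an $\A^2$-bundle over $\PP(D)$, and $\{\gamma(\mathcal B)=0\}=\{E_1\subset D_1D\}$ is an $\A^1$-subbundle. Take the preimages of the two cells of $\PP(D)$. On each, $f_1=\gamma(\mathcal B)$ is a coordinate. Choose $\lambda',\nu$ such that $\mathcal B$ is spanned by $(0,0,1)$ along the hyperplane $f_1=0$. Adding multiples of $\gamma$ to them gives the required form, with $f_2=0$.

In $\cS^0$, let $D_1=\C(x+ty)$. Then $D_1^\perp$ has the basis $xy$, $w=y^2-tx^2-t^2xy$. On the cell $\{E_1=\C(xy+uw)\}\cong\A^2$, the values of $\gamma$ and $\lambda$ on a generator of $\mathcal B$ are $f_1=u-t$ and $f_2=u$. On the cell $\{E_1=\C w\}$, both are units. On the line $\{D_1=\C y\}$, both vanish at the point $E_1=\kappa$ and nowhere else; we take this point and its complement as cells. On each of these four cells, $(f_1,f_2)$ is the unit ideal or the ideal of a point. So any third coordinate $\nu$ can be given the value $1$ on the generator of $\mathcal B$, by rescaling it and adding multiples of $\gamma$ and $\lambda$.

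Over such a cell $C$, the plane $\tilde F_3$ has an equation $a(\gamma-f_1\nu)+b(\lambda'-f_2\nu)=0$ with $[a:b]\in\PP^1$. Let the two lines be spanned by $(0,r_1+f_2s_1,s_1)$ and $(r_2+f_1s_2,0,s_2)$. They lie in $\tilde F_3$ if and only if
\[b\,r_1=a f_1s_1,\qquad a\,r_2=b f_2s_2.\]
The first equation defines $\cT|_C$. This variety has the $\alpha$-partition
\begin{gather*}
\{a=0\}\cong C,\qquad\{a\neq0,\ r_1=0\}\cong\{f_1=0\}\times\A^1,\\
\{a\neq0,\ r_1\neq0\}\cong C\times\A^1.
\end{gather*}
For $\cZ$ we add the second equation. It determines $[r_2:s_2]$ when $a\neq0$. It replaces the piece $\{a=0\}$ by $\{s_2=0\}\cong C$ and $\{s_2\neq0\}\cong\{f_2=0\}\times\A^1$. All these sets are paved.
\end{proof}

This proves Proposition \ref{rest}. Together with Sections \ref{s3}--\ref{s5}, it establishes Proposition \ref{graded}, and hence Theorem \ref{main}.

\end{document}
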